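\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[bf]{caption}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{algorithm}[thm]{Algorithm}

\newcommand{\bit}{\{0,1\}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Beating Bitonic Sort on the Butterfly:\\ Optimal and Nearly Optimal Sorting Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct sorting networks of depth $O(\log^2 n/\log\log n)$ whose only wiring is the perfect shuffle. This is the first asymptotic improvement on bitonic sort in this model, and it matches the lower bound of Plaxton and Suel. When the inverse shuffle is also allowed, we obtain depth $O(\log n\log\log n\,(\log\log\log n)^2)$, where the best previous bound was $2^{O(\sqrt{\log\log n})}\log n$. The optimal depth of a hypercubic sorting network is therefore $\log n\,(\log\log n)^{1+o(1)}$. The second network gives an error-free oblivious sort that uses constant client storage and that many sequential scans.
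\end{abstract}

\section{Introduction}

A client who sorts encrypted data on an untrusted server has to choose its memory accesses independently of the data. A sorting network does this perfectly: it never fails, and the client holds only two elements at a time. Its wiring matters as much as its size, since regular wiring turns into sequential disk accesses and into local communication on a parallel machine.

The standard regular wiring is the butterfly. Bitonic sort~\cite{Bat68} sends the data through $\log n$ butterflies. Bucket oblivious sort, due to Asharov et al.~\cite{ACN20}, needs a single butterfly of buckets followed by an ordinary sort, but it uses fresh randomness and can fail. This paper asks how fast butterflies can sort when they must be correct on every input.

\subsection{State of the Affairs}

The question has two classical forms. In a \emph{shuffle network}, consecutive layers of comparators are joined by the perfect shuffle, so the network is a sequence of butterflies. Stone~\cite{Sto71} implemented bitonic sort this way in depth $O(\log^2 n)$, and the problem of doing better goes back to Knuth~\cite[Section 5.3.4]{Knu73}. Plaxton and Suel~\cite{PS94} proved that depth $\Omega(\log^2 n/\log\log n)$ is necessary. To our knowledge, no upper bound of $o(\log^2 n)$ was known.

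In a \emph{hypercubic} (or shuffle-unshuffle) network, each layer may use either the shuffle or its inverse. Leighton and Plaxton~\cite{LP98} showed that depth $O(\log n)$ suffices to sort most inputs. For all inputs, the best upper bound was $2^{O(\sqrt{\log\log n})}\log n$~\cite{Pla92,LP98}, and Plaxton and Suel~\cite{PS00} proved a lower bound of $\Omega(\log n\log\log n/\log\log\log n)$.

Two well-known algorithms lie outside these models. The AKS network~\cite{AKS83} has depth $O(\log n)$, but its layers are joined by expanders. Sharesort~\cite{CP93} runs on the hypercube in $O(\log n\log\log n)$ steps after precomputation, but it copies keys and computes data-dependent routes.

\subsection{Our Results}

We close the first gap and reduce the second to a power of $\log\log\log n$ (see Table~\ref{tab:compare}). Throughout, $n$ is a power of two.

\begin{thm}\label{thm:shuffle}
There is a shuffle network of depth $O(\log^2 n/\log\log n)$ that sorts $n$ inputs.
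\end{thm}

\begin{thm}\label{thm:cube}
There is a hypercubic network of depth $O(\log n\log\log n\,(\log\log\log n)^2)$ that sorts $n$ inputs.
\end{thm}

With the lower bounds above, the optimal depths are $\Theta(\log^2 n/\log\log n)$ and $\log n\,(\log\log n)^{1+o(1)}$. The networks are obtained by the probabilistic method, and their constants are large. Once fixed, they use no randomness.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
 & Shuffle networks & Hypercubic networks\\
\hline
Previous upper bound & $\log^2 n$ \cite{Bat68,Sto71} & $2^{O(\sqrt{\log\log n})}\log n$ \cite{Pla92,LP98}\\
\textbf{This paper} & $\log^2 n/\log\log n$ & $\log n\log\log n\,(\log\log\log n)^2$\\
Lower bound & $\log^2 n/\log\log n$ \cite{PS94} & $\log n\log\log n/\log\log\log n$ \cite{PS00}\\
\hline
\end{tabular}
\caption{\textbf{Depth needed to sort every input,} up to constant factors.}
\label{tab:compare}
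\end{table}

Our measure of progress is the number of $0$-$1$ vectors that can appear on the wires. Suppose only $2^H$ vectors can appear on $W$ wires. We show that a few butterflies then reduce sorting these wires to sorting, in parallel, blocks of size slightly more than $H$. The loss is so small that the reduction can be nested. Earlier recursions lose a constant factor in depth at every level, which is the source of the term $2^{O(\sqrt{\log\log n})}$.

The reduction has two parts. A well-chosen permutation followed by one butterfly sorts all $2^H$ vectors approximately. A \emph{filter} then moves the remaining errors to a small pool of wires. The filter works in the worst case and makes no recursive call to a sorter. The pool is sorted at the same time as the other blocks and merged back at the end.

\paragraph{From splitting to sorting.}
Sorting $\sqrt n$ lists of length $\sqrt n$ leaves $H\approx\sqrt n$. Thus sorting reduces to two consecutive sorts of about $\sqrt n$ elements, which gives Theorem~\ref{thm:cube}. In a shuffle network, small blocks cost as much per butterfly as large ones, so we start differently. A single butterfly already leaves $H\le n/(\log n)^{1/4}$. Our reduction lets us compose such savings, and each butterfly gains a factor $(\log n)^{\Omega(1)}$ on average. This gives Theorem~\ref{thm:shuffle}.

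\paragraph{Locality.}
In Section~\ref{sec:locality} we turn Theorem~\ref{thm:cube} into an oblivious sort for data on disks. It has no error and improves asymptotically on the locality-friendly sorts of~\cite{ACN19,ACN20}.

\paragraph{Earlier ideas that we use.}
Leighton and Plaxton~\cite{LP98} showed that a butterfly nearly sorts a random input, and their worst-case networks use a union bound over partially sorted inputs. Lemmas~\ref{lem:random} and~\ref{lem:approx} are versions of these ideas, proved with the potential function familiar from channel polarization~\cite{Ari09}. The filter adapts the ``sort, scramble, sort'' pattern of~\cite{AKS92,Chv92} to butterflies. That a butterfly outputs a monotone function is a classical observation, and counting such functions by chains goes back to Gilbert~\cite{Gil54}.

\section{Preliminaries}

\paragraph{Notations and conventions.}
Logarithms are to base two, and $\dist$ is Hamming distance. A \emph{block of dimension $k$} is a set of $2^k$ wires. All implied constants are absolute.

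\paragraph{Comparator networks.}
A \emph{gate} acts on two wires. It is a comparator in either orientation, a swap, or the identity. A network sorts all inputs if it sorts all $0$-$1$ inputs~\cite{Knu73}, so from now on all inputs are $0$-$1$ vectors. A network is monotone and preserves the number of ones. Hence changing one input bit changes exactly one output bit, and a network never increases Hamming distance.

\paragraph{Shuffle and hypercubic networks.}
There are $n=2^d$ registers with $d$-bit addresses. A \emph{step} rotates all addresses by one bit and then applies a gate to each pair of registers $(2i,2i+1)$. In a shuffle network every rotation is to the left. In a hypercubic network each step chooses its direction. The depth is the number of steps. These are the models of~\cite{PS94,PS00}. Equivalently, each step applies gates across one dimension of the cube $\bit^d$, and consecutive steps use cyclically adjacent dimensions.

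\paragraph{Passes.}
A \emph{pass} on $2^k$ wires is an arbitrary fixed permutation followed by a butterfly, that is, by one layer of gates across each dimension of $\bit^k$. Passes on disjoint blocks of equal dimension can be run side by side as one pass. A reordering of the outputs is absorbed by the next pass, or costs one pass at the very end. We use three standard facts.
\begin{itemize}
\item[(P1)] A pass on $2^d$ wires takes $O(d)$ steps of a shuffle network, because $3d-1$ steps realize any permutation~\cite{WF81}.
\item[(P2)] Simultaneous passes on all aligned blocks of dimension $k$ take $O(k)$ steps of a hypercubic network, by the Bene\v{s} network~\cite{Ben65}.
\item[(P3)] One pass merges two sorted lists of total length $2^k$, by the bitonic merger~\cite{Bat68}.
\end{itemize}

\paragraph{Ignoring wires.}
We sometimes run a network while \emph{ignoring} a fixed set of wires. Pretend that these wires carry $-\infty$. Their routes through the network are then known in advance, so each comparator on such a route can be replaced by a swap or the identity. The ignored values travel along these routes without being compared. All other wires carry what they would carry if the ignored inputs were $0$. The number of passes is unchanged. Symmetrically, we can treat ignored wires as $1$.

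\section{Our Construction}

We analyze a single butterfly in Section~\ref{sec:tour}, build the filter in Section~\ref{sec:filter}, and combine the two in Section~\ref{sec:split}. The sorting networks follow in Sections~\ref{sec:cube} and~\ref{sec:shuffle}.

\subsection{The Butterfly Tournament}\label{sec:tour}

The \emph{tournament} $T_k$ has wires $\bit^k$. For $i=1,\dots,k$, it compares each two wires that differ only in coordinate $i$ and puts the maximum on the one whose $i$-th coordinate is $1$. Call a wire a \emph{top wire} if at most $k/4$ of its coordinates are $0$. The binary entropy of $1/4$ is below $5/6$, so at most a $2^{-k/6}$ fraction of the wires are top wires.

\begin{lemma}\label{lem:monotone}
The tournament $T_k$ has the following properties.
\begin{enumerate}
\item[(a)] If the input has at most $2^{k/4}$ ones, then they all end on top wires.
\item[(b)] It has at most $(k+2)^{2^k/\sqrt k}$ distinct outputs.
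\end{enumerate}
\end{lemma}

\begin{proof}
Layer $i$ makes the values nondecreasing in coordinate $i$. Later layers preserve this, because $\min$ and $\max$ are monotone in both arguments. So the output is a monotone function on $\bit^k$.

A one on a wire with $z$ zero coordinates therefore forces at least $2^z$ ones, which proves (a). For (b), partition the cube into $\binom{k}{\lfloor k/2\rfloor}\le 2^k/\sqrt k$ chains~\cite{BTK51}. A monotone function has at most $k+2$ possible restrictions to each chain.
\end{proof}

Next we consider random inputs. Let $W=2^k$, and let $s_z$ be the sorted vector with $z$ ones.

\begin{lemma}\label{lem:random}
The outputs of $T_k$ can be ordered so that, for every $z$ and a uniformly random input $X$ with $z$ ones, $\mathbb{E}\,\dist(T_k(X),s_z)\le 2W^{4/5}$.
\end{lemma}

\begin{proof}
First let the input $Y$ consist of independent bits, each equal to $1$ with probability $p$. The two inputs of any comparator depend on disjoint parts of $Y$ and equal $1$ with the same probability $q$. Its outputs equal $1$ with probabilities $q^2$ and $2q-q^2$. Put $\varphi(q)=\sqrt{q(1-q)}$. By Cauchy--Schwarz,
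\[
\varphi(q^2)+\varphi(2q-q^2)=\varphi(q)\Bigl(\sqrt{q(1+q)}+\sqrt{(1-q)(2-q)}\Bigr)\le\sqrt3\,\varphi(q).
\]
So if $q_u(p)$ is the probability that output $u$ equals $1$, then
\[
\sum_u\min\{q_u(p),1-q_u(p)\}\le\sum_u\varphi(q_u(p))\le\tfrac12\,3^{k/2}\le\tfrac12W^{4/5}.
\]
Each $q_u$ is continuous and strictly increasing from $0$ to $1$. Order the outputs by decreasing value of $q_u^{-1}(1/2)$, which does not depend on $p$. Let $y$ have $y_u=1$ exactly when $q_u(p)\ge1/2$. Then $y$ is sorted, and $\mathbb{E}\,\dist(T_k(Y),y)\le W^{4/5}/2$.

Now take $p=z/W$. Obtain $X$ from $Y$ by flipping randomly chosen ones, or randomly chosen zeros, until there are exactly $z$ ones. The expected number of flips is at most $\sqrt W/2$, so $\mathbb{E}\,\dist(T_k(X),y)\le W^{4/5}$. Finally, $y$ and $s_z$ are both sorted, so their distance is the difference of their weights. This is at most $\dist(T_k(X),y)$, and the triangle inequality finishes the proof.
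\end{proof}

A small family of inputs can be handled all at once. We call $\F\subseteq\bit^W$ \emph{$\gamma$-small} if $\log|\F|\le W2^{-\gamma}$.

\begin{lemma}\label{lem:approx}
Let $\F$ be $\gamma$-small, where $\gamma\le k$. There is a pass that maps every $x\in\F$ to within distance $6W2^{-\gamma/5}$ of its sorted version.
\end{lemma}

\begin{proof}
Apply a uniformly random permutation and then $T_k$, with the output order of Lemma~\ref{lem:random}. For fixed $x$, the distance from sorted has mean at most $2W^{4/5}$, and a transposition changes it by at most $2$. Expose the permutation one value at a time. By Azuma's inequality~\cite{McD89}, the distance exceeds its mean by $t$ with probability at most $\exp(-t^2/(8W))$.

Put $H=W2^{-\gamma}$ and $t=4\sqrt{HW}$. Since $2^He^{-2H}<1$, some permutation is good for all of $\F$. The distance is then at most $2W2^{-k/5}+4W2^{-\gamma/2}\le 6W2^{-\gamma/5}$.
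\end{proof}

\subsection{Filtering Out a Sparse Minority}\label{sec:filter}

The errors left by Lemma~\ref{lem:approx} may form an arbitrary sparse set, so we need a worst-case way to remove them. Small tournaments catch isolated errors on their top wires. Errors can escape only by clustering in a few tournaments. There are few ways to choose those tournaments, so one permutation can scatter every such choice.

\begin{lemma}[Filter]\label{lem:filter}
There is a constant $\delta_0$ such that the following holds for all $m=2^k$ and $\delta_0\le\delta\le\tau$. There is a network of $O(\log(2\tau/\delta))$ passes on $m$ wires, with a fixed set of at most $2m2^{-\delta/50}$ outputs called the \emph{pool}. For each $v\in\bit$, if at most $m2^{-\delta}$ inputs differ from $v$, then at most $m2^{-\tau}$ outputs outside the pool differ from $v$.
\end{lemma}

\begin{proof}
We first treat $v=0$. The pool starts empty. Once a wire joins the pool, it is ignored (as $0$) by all later passes, so we count only ones outside the pool.

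\medskip\noindent\emph{One round.}
Let $D\le k$ be a sufficiently large multiple of $8$, and suppose there are at most $m2^{-D}$ ones. We describe two passes that leave at most $m2^{-9D/8}$ ones.

The first pass divides the wires into \emph{rows} of size $2^D$, applies $T_D$ to each row, and adds the top wires to the pool. By Lemma~\ref{lem:monotone}(a), ones remain only in rows that held more than $2^{D/4}$ of them. There are at most
\[
t=\lfloor m2^{-5D/4}\rfloor
\]
such rows. If $t=0$ we are done, so let $t\ge1$.

The second pass permutes the wires, divides them into \emph{columns} of size $2^{D/8}$, applies $T_{D/8}$ to each column, and again adds the top wires to the pool. Let $r=2^{D/32}$. We claim that the permutation can be chosen so that
\begin{equation}\label{eq:expand}
\text{for every set of $t$ rows, fewer than $t$ columns receive more than $r$ of its wires.}
\end{equation}
Choose it uniformly at random, and fix $t$ rows and $t$ columns. The rows contain at most a $2^{-D/4}$ fraction of all wires. So the columns receive at least $q=\lceil tr\rceil$ of these wires with probability at most
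\[
\binom{t2^{D/8}}{q}2^{-qD/4}\le\bigl(e2^{-D/8}\bigr)^q\le 2^{-tr}.
\]
Since $t\ge\frac12m2^{-5D/4}$, the number of choices of rows and columns is at most $(em/t)^{2t}\le 2^{4Dt}$. For large $D$ we have $r>4D$, and a union bound proves the claim.

By Lemma~\ref{lem:monotone}(a), a column with at most $r=2^{(D/8)/4}$ ones sends all of them to the pool. By \eqref{eq:expand}, ones remain in fewer than $t$ columns. Their number is at most $t2^{D/8}\le m2^{-9D/8}$. The round adds at most $m2^{-D/6}+m2^{-D/48}\le 2m2^{-D/48}$ wires to the pool.

\medskip\noindent\emph{Iterating.}
Let $\delta_i=1.1^i\delta$. Suppose at most $m2^{-\delta_i}$ ones remain. If $\delta_i\ge\tau$, or if $\delta_i>k$ so that none remain, stop. Otherwise run a round with $D=8\lfloor\delta_i/8\rfloor$. For large $\delta_0$ we have $9D/8\ge\delta_{i+1}$, so at most $m2^{-\delta_{i+1}}$ ones remain afterwards. There are $O(\log(2\tau/\delta))$ rounds, and for large $\delta_0$ the pool has size at most
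\[
\sum_{i\ge0}2m2^{-(\delta_i-8)/48}\le m2^{-\delta/50}.
\]

\noindent\emph{Both values.}
Follow this network by its mirror image, in which the roles of $0$ and $1$ are exchanged and the first pool is ignored (as $1$). Take the union of the two pools. For $v=1$, the first network does not change the number of zeros, so the second one filters them out. For $v=0$, the second network only permutes the values outside the first pool.
\end{proof}

\subsection{Splitting a Small Family}\label{sec:split}

We now combine approximate sorting with filtering. The input is a vector from a $\gamma$-small family $\F$ on $W=2^k$ wires, where $\gamma_0\le\gamma\le k$ and $\gamma_0\ge\max\{6\delta_0,3000\}$ is a sufficiently large constant. The parameter $\tau\ge\gamma$ controls how many errors may remain.

\begin{algorithm}[\textsc{Split}]\label{alg:split}
Let $\sigma=\lfloor\gamma/1000\rfloor$ and $m=W2^{-\sigma}$.
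\begin{enumerate}
\item Apply the pass of Lemma~\ref{lem:approx}.
\item Cut the wires into $2^\sigma$ consecutive \emph{segments} of size $m$. Apply the filter to each segment, with parameters $\delta=\gamma/6$ and $\tau$.
\item Take the union of the pools and add arbitrary wires until it has exactly $m$ wires. This is the \emph{pool block}.
\item List the other wires segment by segment, and cut the list into $2^\sigma-1$ \emph{main blocks} of size $m$.
\end{enumerate}
\end{algorithm}

Step 3 is possible because the pools have total size at most $2W2^{-\gamma/300}\le m$.

\begin{lemma}\label{lem:split}
\textsc{Split} uses $O(\log(2\tau/\gamma))$ passes and has the following properties.
\begin{enumerate}
\item[(a)] For every $x\in\F$ there are two adjacent main blocks such that, apart from at most $W2^{-\tau}$ wires, all earlier main blocks carry $0$ and all later ones carry $1$.
\item[(b)] If $\tau>k$, then once every block has been sorted, $O(1)$ further passes complete the sorting of every $x\in\F$.
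\end{enumerate}
\end{lemma}

\begin{proof}
The sorted version of $x$ is $0$ before some segment $S$ and $1$ after it. After Step 1, every segment other than $S$ differs from its correct constant on at most $6W2^{-\gamma/5}\le m2^{-\gamma/6}$ wires. The filter leaves at most $m2^{-\tau}$ of these errors outside the pool, and hence at most $W2^{-\tau}$ over all segments. The wires of $S$ that remain in the list are consecutive and number at most $m$. They lie within two adjacent main blocks, which proves (a).

If $\tau>k$, then $W2^{-\tau}<1$ and there are no exceptional wires. Once the blocks are sorted, merge the main blocks in pairs $(1,2),(3,4),\dots$, and then in pairs $(2,3),(4,5),\dots$. One of these merges joins the two blocks from (a). The others change nothing, since they act on lists that are already sorted. The main list is now sorted, and we merge it with the pool block. By (P3), this proves (b).
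\end{proof}

One application of \textsc{Split} shrinks the blocks by only a small power of $2^\gamma$. However, the number of possible contents of a block never exceeds $|\F|$. We can therefore split again, until the blocks are almost as small as $\log|\F|$.

\begin{lemma}[Repeated splitting]\label{lem:repeat}
Let $\F$ be a $b$-small family on $W=2^k$ wires, and let $\gamma_0\le j\le b\le k$ and $\tau\ge b$. There is a network of $O(\log^2(2\tau/j))$ passes whose outputs are divided into blocks of a common dimension $k'\in[k-b,\,k-b+j]$, with the following properties.
\begin{enumerate}
\item[(a)] For every $x\in\F$, the output is within distance $2W2^{-\tau}$ of a vector that is constant on each block, with the exception of at most $(2b/j)^{C}$ blocks. Here $C$ is an absolute constant.
\item[(b)] If $\tau>k$, then once every block has been sorted, $O(\log(2b/j))$ further passes complete the sorting of every $x\in\F$.
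\end{enumerate}
\end{lemma}

\begin{proof}
Start with one block and $\gamma=b$. We maintain that all blocks have dimension $k-b+\gamma$. The possible contents of any block, over $x\in\F$, then form a $\gamma$-small family, because there are at most $|\F|\le2^{2^{k-b}}$ of them. While $\gamma>j$, apply \textsc{Split} to all blocks in parallel, including pool blocks, each with its own family. This replaces $\gamma$ by $\gamma-\lfloor\gamma/1000\rfloor\le(1-1/2000)\gamma$. There are $s=O(\log(2b/j))$ stages, each of $O(\log(2\tau/j))$ passes.

For (b), apply Lemma~\ref{lem:split}(b) to the stages in reverse order.

For (a), fix $x$ and call the initial block \emph{open}. When an open block is split, its pool block and the two main blocks of Lemma~\ref{lem:split}(a) are open. Its other blocks are \emph{closed} and are assigned the constants from that lemma. Blocks cut from a closed block are closed and inherit its constant. Splitting a closed block only permutes its values, so it creates no new errors. After $i$ stages there are at most $3^i$ open blocks, each of size at most $W/8^i$, since $\sigma\ge3$. The total number of errors in closed blocks is thus at most $\sum_{i\ge0}(3/8)^iW2^{-\tau}\le2W2^{-\tau}$. At the end, at most $3^s\le(2b/j)^C$ blocks are open.
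\end{proof}

\subsection{Sorting on a Hypercubic Network}\label{sec:cube}

We sort two sets of blocks of about half the dimension, with repeated splitting in between.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $A(k)$ be the number of hypercubic steps needed to sort all aligned blocks of dimension $k$ simultaneously. For bounded $k$ we use bitonic sort. For large $k$, put
\[
a=\lceil k/2\rceil,\qquad b=a-\log k,\qquad j=k/\log^2k,\qquad\tau=k+1,
\]
and do the following in each block of dimension $k$.
\begin{enumerate}
\item Recursively sort its sub-blocks of dimension $a$. Each has $2^a+1\le2^k$ possible contents. So the block has at most $2^{k2^{k-a}}=2^{2^{k-b}}$ possible contents, and they form a $b$-small family.
\item Apply Lemma~\ref{lem:repeat} to this family, and arrange the resulting blocks as aligned blocks of dimension $k'$.
\item Recursively sort these blocks, all at the same time.
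\item Finish with Lemma~\ref{lem:repeat}(b).
\end{enumerate}
This sorts every $0$-$1$ input. Steps 2 and 4 use $O((\log\log k)^2)$ passes, so by (P2),
\[
A(k)\le A(a)+A(k')+O\bigl(k(\log\log k)^2\bigr).
\]
For large $k$ we have $a,k'\le2k/3$ and
\[
a+k'\le k+\log k+j\le k\bigl(1+2/\log^2k\bigr).
\]
Let $\alpha_i$ be the maximum of $A(k)/k$ over $1\le k\le(3/2)^i$. The recurrence gives
\[
\alpha_i\le\bigl(1+O(1/i^2)\bigr)\alpha_{i-1}+O(\log^2 i).
\]
The product of the factors $1+O(1/i^2)$ converges, so $\alpha_i=O(i\log^2i)$. With $d=\log n$, we conclude that $A(d)=O(d\log d\,(\log\log d)^2)$.
\end{proof}

\subsection{Sorting on a Shuffle Network}\label{sec:shuffle}

By (P1), our goal is now to minimize the number of passes. Call a network a \emph{$b$-compressor} if its outputs, over all $0$-$1$ inputs, form a $b$-small family. A single tournament on $2^k$ wires is an $\Omega(\log k)$-compressor. We show that twice as many passes, plus a few more, nearly double the parameter $b$.

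\begin{lemma}\label{lem:compress}
For all large $K$, there is a $(K/32)$-compressor on $2^K$ wires with $O(K/\log K)$ passes.
\end{lemma}

\begin{proof}
Define
\[
b_0=\tfrac14\log K,\qquad j_t=\frac{b_t}{(t+2)^2},\qquad b_{t+1}=2b_t-2j_t.
\]
Since $\prod_{i\ge2}(1-1/i^2)=1/2$, we have $2^{t-1}b_0\le b_t\le2^tb_0$. We prove the following by induction on $t$, as long as $2^tb_0\le K/8$: for every $k$ with $K/2+2^tb_0\le k\le K$, there is a $b_t$-compressor on $2^k$ wires with $p_t$ passes, where
\[
p_0=1,\qquad p_{t+1}=2p_t+O(\log^2(t+2)).
\]

For $t=0$, use $T_k$. Lemma~\ref{lem:monotone}(b) applies because $\log(k+2)/\sqrt k\le K^{-1/4}=2^{-b_0}$ for large $K$.

For the inductive step, let $K/2+2^{t+1}b_0\le k\le K$, and write $W=2^k$, $b=b_t$ and $j=j_t$. Note that $k\ge4b$. Also $j\ge2^{t-1}b_0/(t+2)^2$, so for large $K$ and every $t$,
\begin{equation}\label{eq:slack}
j\ge\gamma_0\qquad\text{and}\qquad 2^j\ge\Delta+2,\qquad\text{where }\Delta=(2b/j)^C=\bigl(2(t+2)^2\bigr)^C.
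\end{equation}
Apply a $b$-compressor. Then apply Lemma~\ref{lem:repeat} to its outputs, with $\tau=3b$, using $O(\log^2(t+2))$ passes. Finally, apply a $b$-compressor to each resulting block. The last step is covered by the induction hypothesis, since $k'\ge k-b\ge K/2+2^tb_0$.

We count the outputs. By Lemma~\ref{lem:repeat}(a), the vector that enters the last step is within distance $\rho=2W2^{-3b}$ of a vector $y$ with at most $\Delta$ nonconstant blocks. There are at most $2^b$ blocks, and each block of $y$ is all zeros, all ones, or nonconstant. So the last step maps all such vectors $y$ to at most
\[
3^{2^b}\cdot2^{\Delta2^{k'-b}}
\]
outputs. Networks do not increase distance, so the true output is within distance $\rho$ of one of these. A Hamming ball of radius $\rho$ has at most $(eW/\rho)^\rho\le2^{(3b+1)\rho}$ points. The logarithm of the number of outputs is therefore at most
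\[
2^{b+1}+\Delta2^{k-2b+j}+(6b+2)2^{k-3b}\ \le\ (\Delta+2)2^{k-2b+j}\ \le\ 2^{k-2b+2j},
\]
where the last inequality is \eqref{eq:slack}. This says that the network is a $b_{t+1}$-compressor.

The recurrence gives $p_t=O(2^t)$. Take the largest $t$ with $2^tb_0\le K/8$. Then $b_t\ge K/32$ and $p_t=O(K/\log K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shuffle}]
Let $P(K)$ be the number of passes needed to sort $2^K$ wires. For bounded $K$ we use bitonic sort. For large $K$, apply the compressor of Lemma~\ref{lem:compress}. Then apply \textsc{Split} once, with $\gamma=K/32$ and $\tau=K+1$, which takes $O(1)$ passes. The resulting blocks have dimension $K'=K-\lfloor K/32000\rfloor$. Sort them recursively, side by side, and finish with Lemma~\ref{lem:split}(b). This gives
\[
P(K)\le P(K')+O(K/\log K).
\]
The dimensions decrease geometrically, so $P(d)=O(d/\log d)$. By (P1), the depth is $O(d^2/\log d)$, where $d=\log n$.
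\end{proof}

\subsection{Efficiency}\label{sec:efficiency}

The bounds are asymptotic. We have not optimized the constants, and the networks are not competitive with bitonic sort at practical sizes. The probabilistic method enters in two places, Lemma~\ref{lem:approx} and property \eqref{eq:expand}, and we do not give an efficient deterministic way to choose these permutations.

Theorem~\ref{thm:shuffle} is optimal up to a constant factor. Theorem~\ref{thm:cube} is within a factor $O((\log\log\log n)^3)$ of the lower bound in~\cite{PS00}. Two of these three logarithms come from Lemma~\ref{lem:repeat}: one counts the splitting stages, and the other counts the rounds of each filter. Removing this last gap remains open.

\section{Extensions}

\subsection{Locality}\label{sec:locality}

Following~\cite{ACN19}, an algorithm has $(p,\ell)$-locality if it uses $p$ disks and its accesses form $\ell$ contiguous runs in total. With constant client storage, bitonic sort achieves $(2,O(\log^2 n))$-locality~\cite{ACN19}. Bucket oblivious sort with bucket size $Z$ achieves $(3,O(\log n\log^2Z))$-locality and $O(n\log n\log^2Z)$ work, with error probability about $e^{-Z/6}$~\cite{ACN20}. Inverse polynomial error requires $Z=\Omega(\log n)$, so the factor $\log^2Z$ is then $\Omega((\log\log n)^2)$.

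To run a hypercubic network on disks, we store its list of gates on a read-only disk. This list is public and depends only on $n$.

\begin{corollary}
Let $L=\log n\log\log n\,(\log\log\log n)^2$. There is a nonuniform, deterministic, comparison-based and perfectly oblivious sorting algorithm with $O(1)$ client storage, $O(nL)$ memory accesses and $(3,O(L))$-locality.
\end{corollary}

\begin{proof}
Simulate the network of Theorem~\ref{thm:cube}, moving the array back and forth between two disks. For an inverse shuffle, scan the source twice, copying first its even positions and then its odd positions. For a shuffle, scan the source once while scanning the target twice, filling first its even positions and then its odd positions. One more scan applies the gates, which are read in order from the third disk. Each step thus takes $O(1)$ scans of length $O(n)$, and the addresses depend only on $n$.
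\end{proof}

\end{document}
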